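\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}\def\ZZ{{\mathbb Z}}\def\TT{{\mathbb T}}
\def\A{{\cal A}}\def\B{{\cal B}}\def\C{{\cal C}}\def\E{{\cal E}}\def\F{{\cal F}}
\def\H{{\cal H}}\def\K{{\cal K}}\def\O{{\cal O}}\def\U{{\cal U}}\def\W{{\cal W}}
\def\Y{{\cal Y}}\def\Z{{\cal Z}}
\def\t{{\mathfrak t}}\def\M{{\widetilde M}}\def\m{{\mathsf m}}\def\Ad{{\rm Ad}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\title{\bf On the Structure of Two-Dimensional Conformal Nets with $c=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study two-dimensional local conformal nets with both central charges equal to 1, assuming neither rationality, nor discreteness of the spectrum, nor modular invariance. We associate such a net to every ergodic flow on a probability space, and show that for aperiodic flows the net determines the flow up to time reversal. We then prove that every $c=1$ net comes from a free boson. Either it is a finite index extension of the fixed points of a lattice net under a compact group, or it is the net of an aperiodic flow, or the fixed points of the latter under an involution.
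\end{abstract}

\section{Introduction}

Since the work of Ginsparg \cite{Gi} it has been expected that every unitary conformal field theory with central charge $c=1$ arises from the free boson by compactification and orbifolding. In the operator algebraic setting this is a question about local conformal nets on two-dimensional Minkowski space. For $c<1$ such nets, with parity symmetry, were classified by Kawahigashi and Longo \cite{KL}. Their methods depend on rationality and stop at $c=1$.

The results available at $c=1$ all rest on an additional hypothesis. Among chiral nets, Carpi \cite{Ca} classified those whose Virasoro sectors have finite dimension, and Xu \cite{Xu} those containing a non-vacuum degenerate field. For vertex operator algebras see \cite{CGG,GR}. For full theories the strongest result is due to Eberhardt and Levine \cite{EL}. Starting from the torus partition function, they show that Ginsparg's list contains all modular invariant theories with discrete spectrum. The two-dimensional nets containing both currents were classified by Adamo, Giorgetti and Tanimoto \cite{AGT} when the set of charges is discrete. Without discreteness there is no partition function, and it has remained open whether a $c=1$ net must have anything to do with a free boson.

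We prove that it must, using only the axioms of a conformal net, but that the notion of compactification has to be enlarged. The boson can take its values in any probability space with an ergodic flow (Proposition \ref{flownet}), and the net remembers the flow (Corollary \ref{flowiso}). The non-split net of Morinelli, Tanimoto and Weiner \cite{MTW} is an example with pure point spectrum. Our main result (Theorem \ref{main}) says that every $c=1$ net is either a finite index extension of an orbifold of a lattice net, or the net of a flow, or a $\ZZ_2$-fixed point net of the latter. In the first case we do not list the finite index extensions. The modular invariant ones with discrete spectrum are those of \cite{EL}.

The starting point is the idea of \cite[Theorem 3.5]{Ca}: extend the degenerate Virasoro sectors to the given net by $\alpha$-induction and form the Doplicher--Roberts crossed product. In \cite{Ca} the monodromy is trivial and the crossed product is local. We keep the monodromy, which grades the crossed product by a closed subgroup of ${\rm SO}(4)$; compare \cite{Mu} for finite groups and the outlook of \cite{MS} for compact ones. The central step (Theorem \ref{abelian}) is that the support of this grading has abelian identity component. Locality produces a term in the four-point function for every power of the braiding, and positivity in the crossed channel bounds each of these terms. For a nonabelian group the third power violates the bound. The comparison of two channels was suggested by the argument of Benjamin, Ooguri, Shao and Wang \cite{BOSW} on partition functions with $c>1$.

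\section{Preliminaries}

\subsection{Two-dimensional conformal nets}

We follow \cite{KL}, see also \cite[Sect.~2.1]{AGT}. A {\bf two-dimensional conformal net} $\B$ assigns von Neumann algebras $\B(O)$, on a separable Hilbert space $\H_\B$, to the double cones $O$ of the Einstein cylinder $\RR^2/(2\pi,-2\pi)\ZZ$. It is isotonous and local. It is covariant under a positive energy projective representation $V$ of two copies of the universal cover of ${\rm Diff}^+(S^1)$, and $V(\varphi)$ commutes with $\B(O)$ if $\varphi$ is the identity on $O$. There is a unique M\"obius invariant vector $\Omega$, up to scalars, and it is cyclic. We write $\omega$ for the vacuum state. The Reeh--Schlieder and Bisognano--Wichmann properties and Haag duality hold, the local algebras are type ${\rm III}_1$ factors, and $L_0-\bar L_0$ has integer spectrum.

We call $\B$ a {\bf $c=1$ net} if both central charges of $V$ are 1. Then $V$ generates the subnet $\A={\rm Vir}_1\otimes{\rm Vir}_1$. Subnets are understood to be covariant and to contain $\A$. Isomorphisms and internal symmetries preserve $V$ and $\Omega$.

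For an interval $J$ of the time-zero circle, $\B(J)$ denotes the algebra of the double cone with base $J$, and $J^c$ is the complementary interval. We fix intervals $J_0\Subset I$. For $J_1,J_2\subset I$ we write $J_1<J_2$ if $J_1$ lies to the left of $J_2$. Diffeomorphisms supported in $J$ are implemented in $\A(J)$, and they move any $J'\Subset J$ into any $J_1\subset J$. Hence
\begin{equation}\label{gen}
\B(J)=\A(J)\vee\B(J_1),\qquad J_1\subset J.
\end{equation}
Since ${\rm Vir}_1$ is strongly additive \cite{Xu}, so is the time-zero net of every $c=1$ net. In particular a representation of such a net is determined by the associated bimodule over the algebra of $I$.

\begin{lemma}\label{rigid}
Let $\B,\B'$ be $c=1$ nets. An isomorphism $\B(J)\to\B'(J)$ which preserves the vacuum state and is the identity on $\A(J)$ extends to an isomorphism of nets.
\end{lemma}
\begin{proof}
The implementing unitary intertwines the modular conjugations, and these map $\A(J)$ onto $\A(J^c)$ in the same way in both nets. By strong additivity it intertwines the representations of $\A$, hence $V$ and $V'$. The group acts transitively on double cones.
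\end{proof}

We shall use two general facts. By the {\it splitting theorem} \cite{GK}, if $P$ is a factor, every von Neumann algebra between $P\otimes1$ and $P\otimes{\rm B}(\K)$ has the form $P\otimes R$. By {\it Landstad's theorem} \cite{La}, if an action of $\RR^2$ on a von Neumann algebra admits a continuous group of eigenunitaries $v_y$, one for each character $y$, then the algebra is the crossed product of the fixed points by $\Ad v$.

\subsection{Currents and lattice nets}

Let $\t=\RR^2$ with the form $(\lambda,\lambda')=\lambda_L\lambda'_L-\lambda_R\lambda'_R$. Let $\U$ be the net generated by a left and a right moving ${\rm U}(1)$ current, on its vacuum space $\H_\U$. The algebra $\U(J)$ is generated by Weyl operators $W(f)$, with $f:S^1\to\t$ supported in $J$. Fix a smooth $\kappa\geq0$ supported in $J_0$ with integral 1, and put $\ell(f)=\int f\kappa$. The automorphisms \cite{BMT}
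$$\gamma_\lambda(W(f))=e^{i(\lambda,\ell(f))}W(f),\qquad\lambda\in\t,$$
are localized in $J_0$ and have lowest weights $(\lambda_L^2/2,\lambda_R^2/2)$. For $J_0\Subset J\Subset I$ and $\lambda\neq0$ they are outer on $\U(J)$. There they are implemented by $W(\lambda f_0)$, for a real function $f_0$ supported in $I$ whose derivative on $J$ is a multiple of $\kappa$. We choose the additive constant so that $\int f_0\kappa=0$.

Let $\varphi$ be a diffeomorphism of the time-zero circle supported in $I$, implemented by $V_0(\varphi)\in\A(I)$. By the Sugawara formula $\gamma_\lambda$ adds to each stress tensor a multiple of the current and a scalar quadratic in $\lambda$. The two stress tensors enter the generator of $\varphi$ with opposite signs, so
\begin{equation}\label{cocycle}
\gamma_\lambda(V_0(\varphi))=e^{ic_\varphi(\lambda,\lambda)}\,W(\lambda f_\varphi)\,V_0(\varphi),
\end{equation}
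with a real number $c_\varphi$ and a real function $f_\varphi$. The function $f_\varphi$ is not constant if $\varphi J_0\cap J_0=\emptyset$.

For a discrete subgroup $\Lambda\subset\t$ on which $(\lambda,\lambda)$ is even there is a {\bf lattice net} $\B_\Lambda$ \cite{AGT}. It is generated by $\U$ and by a projective representation of $\Lambda$ implementing $\gamma$.

Let $\F$ be the lattice net of $\Lambda_1=\{(m,n)/\sqrt2: m\equiv n \bmod 2\}$, that is, the ${\rm SU}(2)$ WZW model at level one. It is a Longo--Rehren extension and has no nontrivial sectors \cite{KLM,KL}. The group $G={\rm SO}(4)$ acts on it with $\F^G=\A$, cf.~\cite{Re}. The maximal torus $\TT=\t/\Lambda_1$ satisfies $\F^\TT=\U$. Each $\gamma_\lambda$ extends to an automorphism of $\F(I)$ which is trivial to the left of $J_0$ and acts to the right of $J_0$ as the element $\pm\lambda$ of $\TT$. Conjugating by $G$ we obtain a Borel family of automorphisms $\alpha_g$ of $\F(I)$, $g\in G$, with $\alpha_1={\rm id}$, trivial to the left of $J_0$ and equal to $g$ to its right.

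\section{Nets associated to ergodic flows}

Let $S_t$ be an ergodic measure preserving flow on a standard probability space $X$, and let $Q$ be its generator on $L^2(X)$. The flow is aperiodic exactly when the spectrum of $Q$ is $\RR$. Put $n=(1,1)\in\t$ and represent $\U$ on $\H_\U\otimes L^2(X)$ by
$$\pi=\int\gamma_{sn}\otimes dQ(s).$$
Let $V$ be the associated representation of the diffeomorphisms, $R=1\otimes L^\infty(X)$, and $O_0$ the double cone with base $J_0$. For a double cone $O$ choose $\varphi$ with $\varphi\overline{O_0}\subset O$ and define
$$\B_X(O)=\pi(\U(O))\vee V(\varphi)RV(\varphi)^*.$$

\begin{proposition}\label{flownet}
$\B_X$ is a $c=1$ net with vacuum vector $\Omega\otimes1$.
\end{proposition}
\begin{proof}
Since $n$ is null, $L_0-\bar L_0$ has integer spectrum. A diffeomorphism which is trivial on $O_0$ is therefore implemented in $\A(J_0^c)\otimes1$ and commutes with $R$. Two choices of $\varphi$ agree on $O_0$ up to a diffeomorphism supported in $O$, which is implemented in $\pi(\U(O))$. So $\B_X(O)$ is well defined. Isotony and covariance follow, and $\B_X$ is local with respect to $\pi(\U)$.

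For locality it suffices, by covariance, to show that $R$ commutes with $V(\varphi)RV(\varphi)^*$ for a time-zero diffeomorphism $\varphi$ as in (\ref{cocycle}). Write $W(snf_\varphi)=e^{is\Phi}$. As $(n,n)=0$, Eq.~(\ref{cocycle}) gives $V(\varphi)=e^{i\Phi\otimes Q}(V_0(\varphi)\otimes1)$. If $E_\Phi$ is the spectral measure of $\Phi$, then
\begin{equation}\label{transport}
V(\varphi)(1\otimes F)V(\varphi)^*=\int dE_\Phi(t)\otimes F\circ S_t,\qquad F\in L^\infty(X),
\end{equation}
which commutes with $R$. Finally $L_0+\bar L_0$ is the sum of the vacuum Hamiltonian of $\U$ and $Q^2$. The vacuum is thus unique by ergodicity, and it is clearly cyclic.
\end{proof}

We now show that lattices and flows exhaust the extensions of $\U$.

\begin{proposition}\label{boson}
Let $Q$ be a spectral measure on $\t$ acting on a separable Hilbert space $\K$, and let $\pi=\int\gamma_\lambda\otimes dQ(\lambda)$. Let $\C(J)$, $J\subset I$, be a local net of von Neumann algebras on $\H_\U\otimes\K$, covariant under the unitaries $\pi(V_0(\varphi))$. Assume that:
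\begin{itemize}
\item[(i)] $\C(J)=\pi(\U(J))\vee\C(J_1)$ for $J_1\subset J$, and $\C(J)$ commutes with $\pi(\U(J^c))$;
\item[(ii)] the range of $Q(\{0\})$ is spanned by a unit vector $v$, and $\Omega\otimes v$ is cyclic and separating for each $\C(J)$;
\item[(iii)] $Q$ is concentrated on $\{\lambda:(\lambda,\lambda)\in2\ZZ\}$.
\end{itemize}
Then, for $J_0\Subset J\Subset I$, there is a vacuum preserving isomorphism, identical on $\A(J)$, of $\C(J)$ onto $\B_\Lambda(J)$ or onto $\B_X(J)$ with $X$ aperiodic. The second case occurs exactly when the support of $Q$ is not discrete, and the support is then a null line.
\end{proposition}
\begin{proof}
Choose a real $f_1$ supported in $J$ with $\int f_1\kappa=1$. The $W(yf_1)$, $y\in\t$, are eigenunitaries for $\gamma$. By Landstad's theorem $\U(J)^\gamma$ is generated by the $W(f)$ with $\ell(f)=0$. By Araki's duality theorem \cite{Ar} its center is generated by Weyl operators. Such an operator implements some $\gamma_\lambda$ on $\U(J)$, so $\lambda=0$ and the operator is a scalar. Thus $\U(J)^\gamma$ is a factor.

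By (i) and Haag duality, $\C(J)\subset\U(J)\otimes{\rm B}(\K)$. The unitaries $\pi(W(\lambda f_0))=W(\lambda f_0)\otimes1$ normalize $\C(J)$. To see this, write $f_0$ as the sum of a function supported in $J$ and one vanishing on some $J_1\Subset J$, and use (i). So $\gamma\otimes{\rm id}$ acts on $\C(J)$, and its fixed point algebra lies between $\U(J)^\gamma\otimes1$ and $\U(J)^\gamma\otimes{\rm B}(\K)$. By the splitting theorem it equals $\U(J)^\gamma\otimes R$. Landstad's theorem, with the eigenunitaries $\pi(W(yf_1))=W(yf_1)\otimes e^{i(y,Q)}$, gives
\begin{equation}\label{R}
\C(J)=\pi(\U(J))\vee(1\otimes R)
\end{equation}
and shows that $\Ad e^{i(y,Q)}$ preserves $R$. By (ii), $v$ is cyclic and separating for $R$ and this action is ergodic. Its spectrum $\Sigma={\rm supp}\,Q$ is therefore a closed subgroup of $\t$ \cite{St}, and by (iii) the form is integral on $\Sigma$. If $\Sigma$ is not discrete it contains a line. This line is orthogonal to $\Sigma$, so it is null and equals $\Sigma$.

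Choose $\varphi$ with $\varphi J\cap J=\emptyset$; by covariance we may assume $J$ small enough for this. By locality $1\otimes R$ commutes with its conjugate under $\pi(V_0(\varphi))$.

If $\Sigma=\Lambda$ is discrete, $R$ is generated by eigenunitaries $r_\lambda$ forming a projective representation of $\Lambda$. By (\ref{cocycle}) the commutation property expresses $r_\lambda r_{\lambda'}r_\lambda^*r_{\lambda'}^*$ in terms of $c_\varphi(\lambda,\lambda')$ alone. The commutator determines the class of a 2-cocycle on an abelian group. The same computation applies to $\B_\Lambda$, so (\ref{R}) gives $\C(J)\simeq\B_\Lambda(J)$. This is the argument of \cite{BMT,AGT}.

If $\Sigma$ is a null line we may assume $\Sigma=\RR n$, changing the sign of one current. The computation (\ref{transport}) applies, and $\Phi$ has Lebesgue spectrum. So $R$ commutes with almost all of its translates under the action, and hence with itself. Thus $R=L^\infty(X)$ for an aperiodic ergodic flow, and (\ref{R}) reads $\C(J)=\B_X(J)$.
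\end{proof}

\begin{corollary}\label{flowiso}
The nets of two aperiodic ergodic flows are isomorphic if and only if the flows are isomorphic up to time reversal. The internal symmetries of $\B_X$ which change the sign of both currents correspond to the automorphisms $\iota$ of $X$ with $\iota S_t=S_{-t}\iota$.
\end{corollary}
\begin{proof}
The only chiral fields of weight one in $\B_X$ are the two currents. An isomorphism preserves them up to sign, and the two signs agree because the charges lie on $\RR n$. Applied to $\B_X$, the preceding proof yields an abelian algebra containing $L^\infty(X)$, hence equal to it. So $L^\infty(X)$ is the relative commutant of $\U(J)^\gamma$ in $\B_X(J)^{\gamma\otimes{\rm id}}$, and the flow is implemented by Weyl operators. The isomorphism therefore induces an isomorphism of flows, reversing time if the signs are negative. The converse is clear from the construction.
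\end{proof}

For example, Bernoulli flows have countable Lebesgue spectrum and arbitrary positive entropy \cite{CFS}. They give a continuum of non-isomorphic $c=1$ nets with the same representation of $\U$.

\section{The crossed product and its grading}

Let $\B$ be any $c=1$ net. Consider the closed subgroups $H\subset G$ such that $\F^H$ is isomorphic to a subnet of $\B$. The group $G$ is one of them. Descending chains of compact Lie groups terminate, so we may fix a minimal $H$. Put $M=\B(I)$ and $P=\F(I)$, so that $P^H\subset M$.

For each finite dimensional unitary representation $u$ of $H$ and each $J\subset I$ there are isometries $\psi_j\in\F(J)$ with
$$\psi_i^*\psi_j=\delta_{ij},\qquad\sum_j\psi_j\psi_j^*=1,\qquad k(\psi_j)=\sum_i\psi_iu_{ij}(k)\quad(k\in H).$$
They implement a DHR endomorphism $\rho$ of $\F^H$ \cite{DR}. We extend $\rho$ to $M$ by $\alpha$-induction \cite[Prop.~3.9]{LR}, conjugating with a charge transporter that moves $\rho$ to the left of $I$. The extension $\tilde\rho$ is trivial on $\B(J')$ for $J'>J$. It preserves $M$ by (\ref{gen}), and $\rho\mapsto\tilde\rho$ is a tensor functor.

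As in \cite{Ca} we form the crossed product $\M$ of $M$ by this action of the dual of $H$ \cite{Ro}. It is generated by $M$ and $P$ with the relations $\psi_jx=\tilde\rho(x)\psi_j$, and $H$ acts on it with $\M^H=M$. The vacuum preserving expectation $M\to P^H$ extends to an expectation $E:\M\to P$. We extend $\omega$ as $\omega\circ E$ and write $\Omega$ for the corresponding vector of $L^2(\M)$.

For $J\subset I$ put $\M(J)=\F(J)\vee\B(J)$. Then $\M(J)^H=\B(J)$ and $E(\M(J))=\F(J)$. By the Reeh--Schlieder property $\Omega$ is cyclic for $\M(J)$, and $\B(J)P\Omega$ is total. By construction
\begin{equation}\label{half}
\M(J_1)\ \hbox{ commutes with }\ \B(J_2)\quad\hbox{if } J_1<J_2.
\end{equation}
Locality fails in the other direction. We measure this failure by
\begin{equation}\label{twist}
u_{ij}\cdot x=\psi_i^*x\psi_j,\qquad x\in\M(J),\quad\psi_j\in\F(J'),\quad J<J'.
\end{equation}

\begin{lemma}\label{coaction}
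Eq.~(\ref{twist}) defines an $\omega$-preserving coaction of $H$ on $\M$, which is trivial on $P$ and preserves each $\M(J)$. If $x\in\M(J_1)$, and $y_j\in\M(J_2)$ transform under $u$, with $J_1<J_2$, then
\begin{equation}\label{exchange}
xy_j=\sum_iy_i\,(u_{ij}\cdot x).
\end{equation}
\end{lemma}
\begin{proof}
Two choices of the $\psi_j$ differ by a unitary of $\F^H$ localized to the right of $J$, which commutes with $x$. Intertwiners between representations are also implemented there. So (\ref{twist}) depends only on the function $u_{ij}$, and linearly. The map $x\mapsto(u_{ij}\cdot x)_{ij}$ is a normal $*$-homomorphism, trivial on $\F(J)$.

By (\ref{gen}), $\M(J)$ is generated by $\F(J)$ and $\B(J_1)$ for some $J_1\Subset J$. For $x\in\B(J_1)$ we may take the $\psi_j$ inside $J$, so $\M(J)$ is preserved. Products of the isometries give the tensor product of representations, whence $(ff')\cdot x=f\cdot(f'\cdot x)$ for matrix coefficients $f,f'$. Next, $E(\psi_i^*x\psi_j)=\psi_i^*E(x)\psi_j=\delta_{ij}E(x)$. So $\omega$ is preserved and the coaction extends to $\M$. Finally $y_j=z\psi_j$ with $\psi_j\in\F(J_2)$ and $z=\sum y_i\psi_i^*\in\B(J_2)$. Now (\ref{exchange}) follows from (\ref{half}).
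\end{proof}

Thus $f\cdot x$ is defined for $f$ in the Fourier algebra $A(H)$, with $\|f\cdot x\|\leq\|f\|_A\|x\|$. The maps $x\Omega\mapsto(f\cdot x)\Omega$ extend to a representation of $C(H)$ which commutes with the left and right actions of $P$ and with the modular group. We call its spectral variable $g\in H$ the {\bf twist}. Twists multiply under products and are inverted by the adjoint, and $k\in H$ changes $g$ into $kgk^{-1}$. The spectral measure is therefore equivalent to a probability measure $\nu$ invariant under conjugation and inversion.

A smooth function $F$ on $H\times H$ is an absolutely convergent sum of products of elements of $A(H)$. So it acts on $x\otimes x'$, and the product $\m(F\cdot(x\otimes x'))$ is defined, where $\m(x\otimes x')=xx'$. Put
$$\sigma(a,b)=(aba^{-1},a).$$
Apply (\ref{exchange}) to $f\cdot x$ and $f'\cdot x'$, where $x\in\B(J_1)$, $x'\in\B(J_2)$, $J_1<J_2$, and $f,f'$ are matrix coefficients. Since $x'$ is $H$-invariant, the result is
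\begin{equation}\label{braid}
\m\big(F\cdot(x\otimes x')\big)=\m\big((F\circ\sigma^{-1})\cdot(x'\otimes x)\big)
\end{equation}
for $F=f\otimes f'$, hence for all smooth $F$.

\begin{lemma}\label{fibres}
Let $\W_g$ be the $P$-bimodule $L^2(P)$ with left action twisted by $\alpha_g^{-1}$.
\begin{itemize}
\item[(a)] The decomposition according to the twist is $L^2(\M)=\int_H^\oplus\W_g\otimes\K_g\,d\nu(g)$, with multiplicity spaces $\K_g$.
\item[(b)] $\K_1=\CC$, and the fixed point algebra of the coaction is $P$.
\item[(c)] Fix $J_1<J_2$. The vectors $x\boxtimes x'y\Omega$, with $x\in\B(J_1)$, $x'\in\B(J_2)$, $y\in P$, are total in $L^2(\M)\boxtimes_PL^2(\M)$, and there is a unitary $\varepsilon$ mapping them to $x'\boxtimes xy\Omega$.
\item[(d)] Let $e$ be the projection onto an $H$-invariant sub-bimodule of $L^2(\M)$. Then $e$ commutes with the modular group, and $e\boxtimes e$ commutes with $\varepsilon$.
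\end{itemize}
\end{lemma}
\begin{proof}
We use \cite[Sect.~3]{LR}. There is a canonical endomorphism $\Theta:M\to P^H$ whose restriction $\theta$ to $P^H$ is a DHR endomorphism localized in $J_0$. There is an isometry $w\in P^H$ with $E(x)=w^*\Theta(x)w$ on $M$. Moreover $\hat x=\Theta(x)w$ lies in $\F^H(J)$ if $x\in\B(J)$ and $J\supset J_0$. The map $xy\Omega\mapsto\hat xy\Omega$, for $x\in M$ and $y\in P$, identifies $L^2(\M)$ with $L^2(P)$, compatibly with $H$ and with the right action of $P$. The left action becomes an endomorphism $\tilde\theta$ of $P$ extending $\theta$.

(a) Test on the total vectors $\B(J)P\Omega$ with $J$ slightly larger than $J_0$. By (\ref{half}), $\tilde\theta$ is the identity to the left of $J_0$. By (\ref{twist}), $\sum_i\tilde\theta(\psi_i)u_{ij}=\psi_j$ to the right of $J_0$, where $u_{ij}$ acts as a function of the twist. Hence $y\mapsto\int^\oplus\tilde\theta_g(\alpha_g(y))\,d\nu(g)$ is a normal representation of $P$ which is the identity on both sides of $J_0$. Together with the right action it is a representation of the time-zero net of $\F$, and so a multiple of the vacuum representation. It commutes with the twist, which proves (a).

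(b) Let $\M_1(J)$ be the fixed points of the coaction in $\M(J)$. This algebra acts faithfully on $\W_1\otimes\K_1$, with $\Omega$ cyclic. It commutes with $\F$ on both sides of $J$ and with the right action of $P$, hence with $\F(J^c)\otimes1$. By the splitting theorem $\M_1(J)=\F(J)\otimes\Z$.

The algebra $\Z$ commutes with $P$, and by (\ref{half}) with $\B(J')$ for $J'>J$. So it is central in $\M$, and by covariance under local diffeomorphisms it does not depend on $J$. Since $M$ is a factor, $H$ acts ergodically on $\Z$, and $\Z=L^\infty(H/H')$ for a closed subgroup $H'$. Then $\M_1(J)^H\simeq\F(J)^{H'}$. The projection onto twist 1 in $\H_\B=L^2(M)$ is an $\A(I)$-bimodule map and so commutes with $V$. Hence the algebras $\M_1(J)^H$ belong to a subnet of $\B$, which is isomorphic to $\F^{H'}$ by Lemma \ref{rigid}. By minimality $H'=H$.

(c) Totality follows from that of $\B(J_i)P\Omega$. In the above coordinates $x\boxtimes x'y\Omega=\theta(\hat x)\hat x'y\Omega$. Transporting $\theta$ to $J_1$ and to $J_2$ shows that one of the two DHR braiding operators $\varepsilon=\varepsilon(\theta,\theta)$ satisfies $\varepsilon\,\theta(\hat x)\hat x'=\theta(\hat x')\hat x$.

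(d) The projection $e$ lies in $\theta(P^H)'\cap P^H$, and $e\boxtimes e=e\,\theta(e)$. This commutes with $\varepsilon$ by naturality of the braiding. On $\H_\B$ the projection $e$ commutes with $V$, hence with the modular group by the Bisognano--Wichmann property. Right $P$-linearity extends this to $L^2(\M)$.
\end{proof}

\section{The support of the twist}\label{support}

We shall rotate four-point functions cyclically, so we pass to the continuous cores $P_c\subset M_c$ of $P\subset\M$, see \cite{Ta}. Here $P_c$ is a ${\rm II}_\infty$ factor, and $M_c$ has a trace $\tau$ preserved by the extension of $E$. The coaction extends to $M_c$ with fixed point algebra $P_c$.

Let $\H_2=L^2(M_c)\boxtimes_{P_c}L^2(M_c)$. It is the completion of the space of finite sums of tensors $x\otimes x'$, with $x\in M_c$ and $x'\in M_c\cap L^2$, for the scalar product
$$\langle x\otimes x',y\otimes y'\rangle=\tau\big(y'^*E(y^*x)x'\big).$$
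The algebra $C(H\times H)$ acts on $\H_2$ with spectral measure class $\nu\times\nu$. We have $L^2(M_c)=L^2(\M)\boxtimes_PL^2(P_c)$. So $\varepsilon$ and $e$ extend to $\H_2$ and $L^2(M_c)$, and Lemma \ref{fibres}(c) holds with $y\in P_c\cap L^2$ in place of $y\Omega$. By Lemma \ref{fibres}(d) the extension of $e$ is a $P_c$-bimodule map.

For finite sums $\xi,\eta$ of such tensors, define a distribution $\Psi_{\xi,\eta}$ in the variables $(a,b,a',b')\in H^4$ by
$$\Psi_{\xi,\eta}\big(F(a,b)\overline{F'(a',b')}\big)=\tau\big(\m(F'\cdot\eta)^*\,\m(F\cdot\xi)\big).$$
It is annihilated by the functions $f(ab)-f(a'b')$. So it is a distribution on the manifold $\Y=\{ab=a'b'\}$.

Let $\Gamma\subset\Y$ be a submanifold of codimension $r=\dim H$. A {\bf shrinking sequence} at $\Gamma$ is a finite sum of sequences
\begin{equation}\label{shrink}
\chi_N(z)=\int_{\RR^r}e^{iNt\cdot\rho(z)}w(t,z)\,dt .
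\end{equation}
Here $\rho$ is an $\RR^r$-valued submersion defining $\Gamma$ on an open subset of $\Y$, and $w$ is smooth, with compact support in $t$ and in that subset. The restriction $\chi$ of $\chi_N$ to $\Gamma$ does not depend on $N$. Near $\Gamma$, two defining maps differ by a smooth invertible matrix, which can be absorbed into $t$. Away from $\Gamma$ the sequence tends to zero in $C^\infty$. So we are free to choose $\rho$.

Let $\Gamma_n\subset\Y$ be the graph of $\sigma^n$, parametrized by $(a,b)$. The following lemma is proved in the Appendix.

\begin{lemma}\label{atoms}
\begin{itemize}
\item[(a)] For a shrinking sequence at the diagonal $\Gamma_0$ we have $\Psi_{\xi,\eta}(\chi_N)\to\langle\chi\cdot\xi,\eta\rangle$.
\item[(b)] Let $\Gamma$ be the graph of a diffeomorphism $\O\to\O'$ between small open subsets of $H\times H$ which preserves the product $ab$. For each shrinking sequence at $\Gamma$ supported in $\O\times\O'$ there is a constant $C$ such that
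$$\limsup_N|\Psi_{\xi,\eta}(\chi_N)|\leq C\|\xi\|\,\|\eta\|\qquad\hbox{for all }\xi,\eta.$$
\item[(c)] In the situation of (b), let $F\in C_c^\infty(\O)$ and $F'\in C_c^\infty(\O')$. There is a shrinking sequence at $\Gamma$ with $\chi=F\overline{F'}$ and
$$\limsup_N|\Psi_{\xi,\eta}(\chi_N)|\leq\|F\cdot\xi\|\,\|F'\cdot\eta\|.$$
\end{itemize}
\end{lemma}

\begin{proposition}\label{powers}
We have $\varepsilon F=(F\circ\sigma^{-1})\varepsilon$ on $\H_2$, and $\varepsilon$ is a $P_c$-bimodule map. For every $n\geq0$ and every shrinking sequence at $\Gamma_n$,
$$\Psi_{\xi,\eta}(\chi_N)\to\langle\varepsilon^n\,\chi\cdot\xi,\eta\rangle .$$
\end{proposition}
\begin{proof}
Call $\xi$ separated if it is a finite sum of tensors $x\otimes x'y$ with $x\in\B(J_1)$, $x'\in\B(J_2)$ and $y\in P_c\cap L^2$. Let $\beta\xi$ be the corresponding sum of the $x'\otimes xy$. It represents $\varepsilon\xi$. By (\ref{braid}), $\Psi_{\beta\xi,\eta}$ is the image of $\Psi_{\xi,\eta}$ under $\sigma\times{\rm id}$. Using this in both arguments, and applying Lemma \ref{atoms}(a), we get the first assertion.

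We prove the limit formula by induction, the case $n=0$ being Lemma \ref{atoms}(a). The map $\sigma\times{\rm id}$ sends $\Gamma_n$ to $\Gamma_{n-1}$. So for separated $\xi$ the limit at $\Gamma_n$ is
$$\langle\varepsilon^{n-1}(\chi\circ\sigma^{-1})\,\varepsilon\xi,\eta\rangle=\langle\varepsilon^n\,\chi\cdot\xi,\eta\rangle .$$
Separated vectors are dense in $\H_2$. By Lemma \ref{atoms}(b) and a partition of unity, the formula extends to all $\xi$.

Finally $\Psi_{y\xi,\eta}=\Psi_{\xi,y^*\eta}$ for $y\in P_c$. So the case $n=1$ shows that $\varepsilon$ is left $P_c$-linear. It is right $P_c$-linear by definition.
\end{proof}

\begin{theorem}\label{abelian}
The support $L$ of $\nu$ is a closed normal subgroup of $H$, and its identity component $L^0$ is abelian.
\end{theorem}
\begin{proof}
The set $L$ is invariant under conjugation and inversion. Let $a,b\in L$. For any neighbourhood of $(a,b)$ there are $F$ supported in it and $\xi$ such that $F\cdot\xi\neq0$ in $\H_2$. By Lemma \ref{atoms}(a), $\m(F_1\cdot\xi)\neq0$ for some $F_1$ supported in the same neighbourhood. This vector has twist near $ab$, so $ab\in L$.

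Suppose that $L^0$ is not abelian. Then it contains a normal subgroup $H_s$ of $H$ isomorphic to ${\rm SU}(2)$ or ${\rm SO}(3)$. We derive a contradiction in three steps.

\smallskip
{\it Step 1: two Jacobians.} With $k=ab$ we have
$$\sigma^3(a,b)=(a_3,b_3)=(kaba^{-1}k^{-1},\ kak^{-1}).$$
On $H^0\times H^0$ consider the maps
$$\pi_1(a,b)=(b,b_3^{-1}),\qquad\pi_2(a,b)=(a^{-1},a_3).$$
Let $d_1$ be the Jacobian of $a\mapsto b_3$ at fixed $b$, and $d_2$ that of $b\mapsto a_3$ at fixed $a$, with respect to Haar measure. These are real analytic functions. Each of the two maps conjugates its variable by an element depending on $(a,b)$. So it preserves conjugacy classes, and its differential is isometric transversally to them. Hence, where $d_i\neq0$, the map $\pi_i$ is a local diffeomorphism which pulls $\nu\times\nu$ back to $|d_i|\,\nu\times\nu$.

Let $C_0\subset H_s$ be the class coming from the imaginary unit quaternions. Let $a,b\in C_0$ lie at angles $0$ and $\vartheta$ on a great circle. Conjugation by $a$ sends the angle $\vartheta$ to $-\vartheta$, and conjugation by $k$ rotates the circle by $-2\vartheta$. So $a_3$ is at angle $-3\vartheta$ from $a$, and $b_3$ is at angle $-3\vartheta$ from $b$. On the complementary ideal of the Lie algebra both differentials are the identity. Therefore
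$$d_1=d_2=\frac{3\sin3\vartheta}{\sin\vartheta}=3(4\cos^2\vartheta-1).$$
This takes both signs. By continuity, $d_1$ and $d_2$ take both signs on $C\times C'$ for all $H^0$-classes $C,C'$ in a small invariant neighbourhood $Y_0$ of $C_0$. Since $C\times C'$ is a connected analytic manifold, $d_1d_2$ has a zero on it and does not vanish identically. As $\nu$ is invariant under conjugation, we obtain
\begin{equation}\label{small}
(\nu\times\nu)\{(a,b)\in Y\times Y:\ 0<|d_1d_2|<\delta\}>0
\end{equation}
for every $\delta>0$ and every invariant $Y\subset Y_0$ with $\nu(Y)>0$. Note that $\nu(Y_0)>0$, because $C_0\subset L$.

\smallskip
{\it Step 2: the crossed channel.} Fix a projection $p\in P_c$ with $\tau(p)=1$ and put $P_0=pP_cp$. For $x_1,x_2,y_1,y_2\in pM_cp$ the trace property gives
$$\tau\big((y_1y_2)^*x_1x_2\big)=\tau\big((x_1^*y_1)^*x_2y_2^*\big).$$
Hence $\Psi_{x_1\otimes x_2,\,y_1\otimes y_2}$ equals $\Psi_{x_2\otimes y_2^*,\,x_1^*\otimes y_1}$ in the variables $(b,b'^{-1},a^{-1},a')$. In these variables $\Gamma_3$ is parametrized by $(\pi_1,\pi_2)$. Near a point where $d_1d_2\neq0$ it is thus the graph of $\pi_2\pi_1^{-1}$, which preserves the product.

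Let $\O$ be a small neighbourhood of such a point $(a,b)$. Let $F,F'$ be smooth with compact support in $\pi_1(\O)$ and $\pi_2(\O)$, and put $\chi=(F\circ\pi_1)\overline{(F'\circ\pi_2)}$ on $\O$. Take the shrinking sequence of Lemma \ref{atoms}(c) in the new variables, and compute its limit by Proposition \ref{powers} in the old ones. This gives
\begin{equation}\label{cross}
\big|\langle\varepsilon^3\chi\cdot(x_1\boxtimes x_2),\,y_1\boxtimes y_2\rangle\big|
\leq\|F\cdot(x_2\boxtimes y_2^*)\|\ \|F'\cdot(x_1^*\boxtimes y_1)\| .
\end{equation}
Both sides are $L^2$-continuous in each of the four entries, as long as the other three are left and right $P_0$-bounded vectors. Replacing one entry at a time, we see that (\ref{cross}) holds for all such bounded vectors in $pL^2(M_c)p$.

\smallskip
{\it Step 3: choice of the vectors.} The centralizer of $g$ in $H$ acts projectively on $\K_g$. The $H$-invariant bimodule maps of $L^2(\M)$ form the direct integral, over the conjugacy classes, of the commutants of these actions. Let $e$ be a nonzero abelian projection of this algebra, supported in $Y_0$. Its fibres are irreducible projective representations of compact groups, so they are finite dimensional.

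By Lemma \ref{fibres}(a) the fibres of $eL^2(M_c)$ are then finite sums of invertible $P_c$-bimodules. The number of summands and their left and right dimensions are class functions. Let $Y\subset Y_0$ be an invariant set of positive measure on which the fibres are nonzero and all these numbers are bounded. Write $\E_g$, $g\in Y$, for the fibres of $p\,eL^2(M_c)\,p$. We can choose finitely many measurable sections $\zeta_i$, vanishing outside $Y$, such that:
\begin{itemize}
\item the $\zeta_i(g)$ form a Pimsner--Popa basis of the right $P_0$-module $\E_g$;
\item they are left and right bounded, uniformly in $g$.
\end{itemize}
The right dimension of $\E_g$ is bounded below on $Y$.

By Lemma \ref{fibres}(d) and Proposition \ref{powers}, $\varepsilon^3$ decomposes into unitary bimodule maps $\E_a\boxtimes\E_b\to\E_{a_3}\boxtimes\E_{b_3}$. Let $n_{ijkl}(a,b)\in P_0$ be the matrix of this map from the basis $\zeta_i\boxtimes\zeta_j$ to the basis $\zeta_k\boxtimes\zeta_l$. Then
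$$\|n_{ijkl}\|\leq1,\qquad\sum\|n_{ijkl}\|_2^2=\dim\E_a\cdot\dim\E_b .$$
Since $\|n\|_1\geq\|n\|_2^2$ for a contraction $n$, there is a constant $c_0>0$ with the following property. For almost every $(a,b)\in Y\times Y$ there are indices, and a unitary $v$ in a fixed countable dense set of unitaries of $P_0$, such that
\begin{equation}\label{lower}
|\tau(v^*n_{ijkl}(a,b))|\geq c_0 .
\end{equation}

Now apply (\ref{cross}) to $x_1=\zeta_i$, $x_2=\zeta_j$, $y_1=\zeta_k$ and $y_2=\zeta_lv$. The uniform bounds on the sections give
$$\Big|\int\tau(v^*n_{ijkl})\,(F\circ\pi_1)\overline{(F'\circ\pi_2)}\,d(\nu\times\nu)\Big|\leq C\,\|F\|_{L^2(\nu\times\nu)}\|F'\|_{L^2(\nu\times\nu)},$$
with $C$ independent of $\O$, $v$ and the indices. This extends to all square integrable $F,F'$. By the change of variables of Step 1 it implies $|\tau(v^*n_{ijkl})|\leq C|d_1d_2|^{1/2}$ almost everywhere on $\{d_1d_2\neq0\}$. Together with (\ref{lower}), this shows that $|d_1d_2|\geq(c_0/C)^2$ at almost every point of $Y\times Y$ where $d_1d_2\neq0$. This contradicts (\ref{small}).
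\end{proof}

\section{The structure of $c=1$ nets}

By Theorem \ref{abelian} the group $L^0$ is a torus. After a conjugation in $G$ we may assume $L^0\subset\TT$. Let $D$ be a closed normal subgroup of $H$ with $L^0\subset D\subset\TT$. The twist grades $\M$ by the finite group $LD/D$. Let $\M_D(J)$ be the neutral component of $\M(J)$, and put
$$\B_D(J)=\M_D(J)^H,\qquad\C_D(J)=\M_D(J)^D.$$
As in the proof of Lemma \ref{fibres}(b), the $\B_D(J)$ belong to a subnet $\B_D$ of $\B$. Its index is finite, since the expectation onto the neutral component satisfies the Pimsner--Popa inequality with constant $|LD/D|^{-1}$.

\begin{proposition}\label{CD}
$\C_D$ satisfies the assumptions of Proposition \ref{boson}. Consequently $\B_D$ is isomorphic to the fixed points of a net $\B_\Lambda$, or of a net $\B_X$ with $X$ aperiodic, under an action of $H/D$ by internal symmetries.
\end{proposition}
\begin{proof}
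The $H$-finite elements of $\C_D(J_2)$ transform under representations $u$ which are trivial on $D$. For these $u_{ij}\cdot x=\delta_{ij}x$ on $\M_D$. So $\C_D$ is local by (\ref{exchange}). It contains $\F^D\supset\U$ and is covariant under local diffeomorphisms. This gives (i), as in (\ref{gen}).

Its Hilbert space is a $\U(I)$-sub-bimodule of $\int_D^\oplus\W_g\otimes\K_g\,d\nu(g)$. For $g\in\TT$, the restriction of $\W_g$ to $\U$ is the sum of the $\gamma_\lambda$ over a coset of $\Lambda_1$ lying over $g^{\pm1}$. So the representation of $\U$ has the required form. The charge $\lambda=0$ occurs only over $g=1$, and only once by Lemma \ref{fibres}(b). The vector $\Omega$ is separating for $\C_D(J)$. It is cyclic because the expectation onto $\C_D(I)$ preserves $\M(J)$. This proves (ii).

The charges of $\F^D$ are the $\lambda'\in\Lambda_1$ which pair integrally with every $\lambda$ lying over $D$. Hence $e^{2\pi i(L_0-\bar L_0)}=e^{i\pi(Q,Q)}$ commutes with $\F^D(I)$. It is the identity on $\B_D(I)\Omega\subset\H_\B$. This subspace is cyclic for $\F^D(I)$, because the products of $P$ and $\B_D(I)$ are total in $\M_D(I)$. This proves (iii).

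The group $H/D$ acts on $\C_D(J)$, fixing $\A(J)$ and $\omega$, with fixed points $\B_D(J)$. The last assertion follows from Proposition \ref{boson} and Lemma \ref{rigid}.
\end{proof}

\begin{theorem}\label{main}
Every $c=1$ net $\B$ satisfies one of the following.
\begin{itemize}
\item[(a)] There are a lattice net $\B_\Lambda$ and a compact group $K$ of internal symmetries of $\B_\Lambda$ such that $\B_\Lambda^K$ is isomorphic to a finite index subnet of $\B$.
\item[(b)] There is an aperiodic ergodic flow $(X,S_t)$ such that $\B$ is isomorphic to $\B_X$, or to the fixed point net $\B_X^\iota$ of an involution $\iota$ of $X$ with $\iota S_t=S_{-t}\iota$.
\end{itemize}
\end{theorem}
\begin{proof}
Apply Proposition \ref{CD} with $D=L^0$. If we obtain a lattice net, (a) holds. Otherwise the charges of $\C_D$ fill a null line. Since $P$ and $\B_D(I)$ generate $\M_D(I)$, every element of $L^0$ lies in the support of the twist on $\C_D$. So $L^0$ is the image of the null line in $\TT$, that is, the group of rotations of one plane in $\RR^4$. Hence $H$ lies in the normalizer ${\rm S}({\rm O}(2)\times{\rm O}(2))$ of $L^0$. This group has identity component $\TT$, and its other component changes the sign of both currents.

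Now apply Proposition \ref{CD} with $D=H\cap\TT$. Again (a) holds if we obtain a lattice net. Otherwise, by Corollary \ref{flowiso}, $\B_D$ is $\B_X$ or $\B_X^\iota$ as in (b), according as $H=D$ or not. It remains to show that $\B=\B_D$.

If not, then $H\neq D$ and $\B$ is $\ZZ_2$-graded with even part $\B_D$. Choose $J_1<J_2<J_3$ with $J_0\Subset J_1$. Since $\B_D(J_2)$ is a type III factor, $\B(J_2)$ contains an odd unitary $v$. By (\ref{half}) and (\ref{exchange}), $\Ad v$ is the identity on $\C_D(J_1)$ and equals $\iota$ on $\C_D(J_3)$.

Consider the copy $R\subset\C_D(J_1)$ of $L^\infty(X)$, and its translate in $\C_D(J_3)$ under a diffeomorphism. These two commuting algebras define a joint spectral measure on $X\times X$. By (\ref{transport}) it is concentrated on the pairs $(z,z')$ lying on a common orbit of the flow. Conjugation by $v$ shows that its null sets are preserved by ${\rm id}\times\iota$. Hence $\iota z'$ lies on the orbit of $z'$ for almost every $z'$, say $\iota z'=S_{t(z')}z'$. By aperiodicity the function $t$ is well defined and measurable, and
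$$t(S_sz')=t(z')-2s .$$
Its distribution is therefore a translation invariant probability measure on $\RR$, which is impossible.
\end{proof}

In case (b) the spectrum of $L_0+\bar L_0$ accumulates at zero. So every $c=1$ net with a gap above the vacuum satisfies (a). We end with two further consequences. The first removes, for one current of each chirality, the discreteness assumption of \cite{AGT}.

\begin{corollary}
A $c=1$ net containing $\U$ is isomorphic to a lattice net or to the net of an aperiodic ergodic flow.
\end{corollary}
\begin{proof}
We can choose the minimal group $H$ inside $\TT$. Then apply Proposition \ref{CD} with $D=H$.
\end{proof}

\begin{corollary}
If the only left moving observables of a $c=1$ net $\B$ are those of ${\rm Vir}_1$, then the left Virasoro algebra acts on $\H_\B$ as a direct sum of representations with lowest weights $j^2/4$, $j\in\ZZ$.
\end{corollary}
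\begin{proof}
The left projection $G\to{\rm SO}(3)$ maps $H$ onto ${\rm SO}(3)$, since otherwise $\F^H$ would contain further left moving observables. The image of $L$ is then a normal subgroup of ${\rm SO}(3)$ with abelian identity component, so it is trivial. For $g$ with trivial left projection, the left Virasoro algebra acts on $\W_g$ through untwisted representations of ${\rm SU}(2)$ at level one. These contain only the stated weights \cite{Re}. The claim follows from Lemma \ref{fibres}(a).
\end{proof}

\appendix
\section{Appendix}

We prove Lemma \ref{atoms}. A function $w$ as in (\ref{shrink}) can be extended from $\Y$ to $H^4$ and expanded in a Fourier series in local coordinates. This gives
\begin{equation}\label{expand}
w=\sum_jw_j(t)\,F_j(a,b)\,\overline{F'_j(a',b')},
\end{equation}
with supports in fixed compact sets and with terms rapidly decreasing in every $C^s$ norm.

\smallskip
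{\it Proof of (a).} Take $\rho=\log(a'^{-1}a)$ and a cutoff $h$ equal to 1 near $1\in H$. A term of (\ref{expand}) gives the function $h_N(a'^{-1}a)F_j\overline{F'_j}$, where
$$h_N(g)=h(g)\int e^{iNt\cdot\log g}\,w_j(t)\,dt .$$
Let $\nabla^2$ be the Laplacian of $H$ and let $2s>r/2$. The Cauchy--Schwarz inequality and Weyl's law give
$$\|h_N\|_A\leq CN^{r/2}\|(1-N^{-2}\nabla^2)^sh_N\|_2 .$$
By scaling, the right side is bounded by a fixed $C^{s'}$ norm of $w_j$, uniformly in $N$. Moreover $h_N(1)=\int w_j$, and $h_N\to0$ pointwise away from 1.

By Lemma \ref{fibres}(b) it follows that $h_N\cdot z\to(\int w_j)E(z)$ for $z\in M_c\cap L^2$, boundedly and in $L^2$. Cutting by finite projections of $P_c$, we get the same limit $\sigma$-weakly for all $z\in M_c$. Now
$$\Psi_{x\otimes x',\,y\otimes y'}\big(h_N(a'^{-1}a)\big)=\tau\big(y'^*\,(h_N\cdot(y^*x))\,x'\big),$$
and this tends to $(\int w_j)\langle x\otimes x',y\otimes y'\rangle$. The vectors $F_j\cdot\xi$ and $F_j'\cdot\eta$ are absolutely convergent sums of elementary tensors. So (a) holds for each term of (\ref{expand}), and by dominated convergence for $w$. The proof also bounds $\sup_N|\Psi_{\xi,\eta}(\chi_N)|$ by a $C^s$ norm of $w$, for $s$ large and fixed support.

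\smallskip
{\it Proof of (b) and (c).} Let $q:\O\to\RR^r$ be a local coordinate of the first component $a$. Let $q'$ be the function on $\O'$ which corresponds to $q$ under the given diffeomorphism. Together with the product, $q$ and $q'$ are charts on $\O$ and $\O'$. So we may take $\rho=q(a,b)-q'(a',b')$.

Suppose first that $w=w_0(t)F\overline{F'}$, with $|w_0|\leq w_+\in C_c^\infty(\RR^r)$. Then
$$\Psi_{\xi,\eta}(\chi_N)=\int w_0(t)\,\big\langle\m(e^{iNt\cdot q}F\cdot\xi),\ \m(e^{iNt\cdot q'}F'\cdot\eta)\big\rangle_{L^2(M_c)}\,dt .$$
By the Cauchy--Schwarz inequality its squared modulus is at most
$$\int w_+(t)\,\|\m(e^{iNt\cdot q}F\cdot\xi)\|_2^2\,dt\ \cdot\int w_+(t)\,\|\m(e^{iNt\cdot q'}F'\cdot\eta)\|_2^2\,dt .$$
The two factors are the values of $\Psi_{\xi,\xi}$ and $\Psi_{\eta,\eta}$ on shrinking sequences at the diagonal. By (a) they tend to $(\int w_+)\|F\cdot\xi\|^2$ and $(\int w_+)\|F'\cdot\eta\|^2$. Taking $w_0=w_+$ with integral 1 proves (c).

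For (b) we sum these estimates over the terms of (\ref{expand}). The uniform bound obtained in (a) allows us to take the upper limit term by term. Since $\|F_j\cdot\xi\|\leq\|F_j\|_\infty\|\xi\|$, and likewise for $\eta$, the resulting constant does not depend on $\xi$ and $\eta$. \qed

\end{document}
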